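\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bP{\mathbb{P}}
\newcommand\bE{\mathbb{E}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cK{\mathcal{K}}
\newcommand\cT{\mathcal{T}}
\newcommand\fg{\mathfrak{g}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Div{\operatorname{div}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\newcommand{\mysection}[1]{\section{#1}\setcounter{equation}{0}}
\numberwithin{equation}{section}

\begin{document}

\title[The De Giorgi--Nash theorem]{The De Giorgi--Nash theorem under
H\"ormander's condition for equations with vector fields irregular in
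the time variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider degenerate parabolic equations in divergence form built
from a measurable uniformly elliptic matrix and from vector fields
that are smooth in space and satisfy H\"ormander's condition of step
$r$ at each time. Weak solutions are shown to be H\"older continuous
if the fields have $(r-1)/2$ derivatives in time. This threshold is
exact: below it bounded solutions can be discontinuous, even if the
matrix is continuous and close to the identity. We also prove H\"older
continuity for stochastic equations with transport noise and
measurable leading coefficients under the full H\"ormander condition,
in which brackets with the drift and with the noise fields are counted.
\end{abstract}

\maketitle

\mysection{Introduction}

The subject of this article is the continuity of weak solutions of
\begin{equation}\label{eq}
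\partial_{t}u=X_{i}(a^{ij}X_{j}u)+b^{i}X_{i}u+X_{0}u
\end{equation}
and of its stochastic counterpart. The matrix $a$ is uniformly
elliptic and only measurable. The vector fields $X_{i}$ are smooth in
the space variables, need not be smooth in time, and may span the
space only after their brackets are added.

Krylov \cite{Kr1} showed that, when $a$ is the unit matrix and $b=0$,
H\"ormander's theorem \cite{Ho} on smoothness in $x$ requires no
regularity of the fields in $t$. His aim, pursued in \cite{Kr2,Kr3},
was to treat stochastic partial differential equations (SPDEs) and
filtering problems. There the noise is removed by a stochastic flow,
which leaves fields as irregular as a Wiener path. To reach nonlinear
equations one also needs the theorem of De Giorgi \cite{DG} and Nash
\cite{Na}. For nondegenerate equations that theorem, too, ignores the
dependence on $t$, and one would expect the two results to combine.

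They do not, and we find exactly how much regularity is needed.
Suppose that the brackets of length at most $r$ span the space. If
the fields have $(r-1)/2$ derivatives in $t$, all weak solutions of
\eqref{eq} are H\"older continuous (Theorem \ref{thm det}). With any
smaller number of derivatives, bounded solutions can be discontinuous
in dimension three and higher (Theorem \ref{thm example}). The fields
coming from SPDEs are in general below this threshold for every
$r\geq2$. Nevertheless, we prove the De Giorgi--Nash theorem for SPDEs,
and we do so under the full H\"ormander condition
(Theorem \ref{thm spde}).

For fields independent of $t$ and without drift, H\"older continuity
is well known; see \cite{Sa,CCR}. Kolmogorov and kinetic equations are
treated in \cite{WZ,GIMV}. Dietert and Hirsch \cite{DH} proved local
boundedness and a weak Harnack inequality for general systems with
drift whose fields are smooth in $(t,x)$. For uniformly parabolic
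SPDEs, a weak Harnack inequality is in \cite{DaG}, and H\"older
continuity with smooth transport noise is due to Agresti, Sauerbrey,
and Veraar \cite{ASV}. They apply the deterministic theorem after a
random change of variables, and our example shows why this cannot
simply be repeated for degenerate equations. A pathwise theory of
kinetic equations with rough forcing is developed in \cite{LPW}.
Brackets with the noise fields appear, for smooth coefficients, in
the work on conditional laws \cite{BM,KS,CM}.

The proofs borrow several ideas. Estimating the overlap of two
solutions of the adjoint equation goes back to Nash, and we organize
the iteration as in Harris's theorem (see \cite{HM}). Comparison of
the rough equation with the smooth one is the principle of \cite{DH}.
Our relative entropy estimate is of the type found in \cite{BRS}. We
use the lifting of Rothschild and Stein \cite{RS} in Goodman's form
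\cite{Go}, and we remove the noise as in \cite{Kr2}.

The results are stated in Section \ref{sec main}. Section
\ref{sec group} deals with diffusions on nilpotent groups, and Section
\ref{sec prelim} with estimates at one scale. In Section
\ref{sec estimate} these are combined into a general criterion, which
is verified in Section \ref{sec proofs}. Section \ref{sec example}
contains the example and can be read independently.

We end with some notation. A vector field is identified with a
first-order operator in $x$, and $X^{*}=-X-\Div X$ is its adjoint.
Repeated indices are summed, and $i,j$ range over $1,...,d_{1}$ when
they label fields. We write $Xu=(X_{1}u,...,X_{d_{1}}u)$ and
$D_{l}=\partial/\partial x^{l}$. By $\|\cdot\|_{p}$ we mean the
$L_{p}$-norm in the space variables, and $\|\mu\|_{1}$ is the total
variation of a measure $\mu$. The pull-back of $X$ by a diffeomorphism
$\psi$ is $\psi^{*}X=(D\psi)^{-1}X\circ\psi$. H\"older spaces
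$C^{\alpha}$ refer to the Euclidean distance.

\mysection{The setting, the ideas, and the main results}
\label{sec main}

Let $\cC^{0}$ be the set of Borel functions or vector fields on
$(0,1)\times\bR^{d}$ all of whose derivatives in $x$, of every order
including zero, are bounded. This is the class used in \cite{Kr1}.
Let $\gamma=k+\gamma'$ with an integer $k\geq0$ and $\gamma'\in(0,1]$.
We write $f\in\cC^{\gamma}$ if each $x$-derivative of $f$ has $k$
bounded derivatives in $t$, the last of which is $\gamma'$-H\"older
continuous in $t$ uniformly in $x$. For $\gamma<0$ set
$\cC^{\gamma}=\cC^{0}$.

Fix $\nu\in(0,1]$. Throughout, $a$ and $b$ are measurable and
\begin{equation}\label{ell}
a^{ij}y_{i}y_{j}\geq\nu|y|^{2},\quad|ay|\leq\nu^{-1}|y|\quad
\forall y\in\bR^{d_{1}},\qquad|b|\leq\nu^{-1}.
\end{equation}
The matrix $a$ need not be symmetric. A {\em weak solution\/} of
\eqref{eq} in an open set $G\subset(0,1)\times\bR^{d}$ is a function
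$u$ such that $u,Xu\in L_{2}(G)$ and \eqref{eq} holds in the sense of
distributions. The following lemma justifies our energy computations.

\begin{lemma}\label{lem chain}
Let $U_{i}\in\cC^{0}$. Suppose that on a time interval
$p=(p^{1},...,p^{k})$ satisfies
$\partial_{t}p^{l}=U_{i}^{*}F^{il}+f^{l}$, where $p,Up,F,f$ are square
integrable. Then $p$ has a version that is continuous in $t$ with
values in $L_{2}$. If $\zeta=\zeta(x)\in C_{0}^{\infty}$, and $\Phi$
has bounded continuous second derivatives on a closed convex set
containing the range of $p$, then
$$
\frac{d}{dt}\int\zeta\Phi(p)\,dx=\int\big[F^{il}U_{i}(\zeta
\Phi_{p^{l}}(p))+f^{l}\zeta\Phi_{p^{l}}(p)\big]\,dx.
$$
\end{lemma}

Proof. Let the index $\varepsilon$ denote mollification in $x$. By
Friedrichs' commutator lemma, $Up_{\varepsilon}\to Up$ and
$(U_{i}^{*}F^{il})_{\varepsilon}-U_{i}^{*}F^{il}_{\varepsilon}\to0$ in
$L_{2}$. The ordinary chain rule applies to $p_{\varepsilon}$. Used
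for $\|p_{\varepsilon}-p_{\varepsilon'}\|_{2}^{2}$, it shows that
$p_{\varepsilon}$ converges in $L_{2}$ uniformly in $t$. Used for
$\int\zeta\Phi(p_{\varepsilon})\,dx$, it gives the formula in the
limit. \qed

Here is where the threshold comes from. In time $\delta^{2}$ a
diffusion along a system of step $r$ spreads over a set containing a
Euclidean ball of radius about $\delta^{r}$. Meanwhile fields of class
$\cC^{\gamma}$ deviate from their Taylor polynomials in $t$ by
$\delta^{2\gamma}$, and this displaces the diffusion by
$\delta^{1+2\gamma}$. If $1+2\gamma\geq r$, the displacement does not
change the geometry.

\begin{assumption}\label{ass step}
At every $(t,x)\in G$ the fields $X_{1}(t),...,X_{d_{1}}(t)$ and their
brackets of length at most $r$ span $\bR^{d}$.
\end{assumption}

\begin{theorem}\label{thm det}
Let $r\geq2$, $X_{1},...,X_{d_{1}}\in\cC^{(r-1)/2}$,
$X_{0}\in\cC^{(r-3)/2}$, and let Assumption \ref{ass step} hold. For
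any compact $\Gamma\subset G$ there are $\alpha>0$ and $N$, depending
only on $\nu,G,\Gamma$, and the fields, such that every weak solution
of \eqref{eq} in $G$ has a version satisfying
\begin{equation}\label{holder}
\|u\|_{C^{\alpha}(\Gamma)}\leq N\|u\|_{L_{2}(G)}.
\end{equation}
\end{theorem}

If $1+2\gamma<r$, some directions can be kept almost frozen over many
consecutive scales while others are active. The coefficient $a$ can
then carry information from one direction to another with an error
that is summable over all scales.

\begin{theorem}\label{thm example}
Let $r\geq2$, $d=d_{1}\geq3$, and $\varepsilon>0$. There are fields
$X_{1},...,X_{d}$, a diagonal matrix $a$, and a bounded weak solution
of $\partial_{t}u=X_{i}(a^{ij}X_{j}u)$ in a neighborhood of $(1/2,0)$
with the following properties.

(i) The fields are divergence free, belong to $\cC^{\gamma}$ for every
$\gamma<(r-1)/2$, and satisfy Assumption \ref{ass step} in
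$(0,1)\times\bR^{d}$.

(ii) The matrix $a$ is uniformly continuous and
$|a^{ij}-\delta^{ij}|\leq\varepsilon$.

(iii) The essential oscillation of $u$ in every neighborhood of
$(1/2,0)$ is at least one.
\end{theorem}

We turn to SPDEs. Let $w^{1},...,w^{d_{2}}$ be independent Wiener
processes with respect to a filtration satisfying the usual
conditions. Let $X_{1},...,X_{d_{1}}$ and $Z_{0},...,Z_{d_{2}}$ be
smooth nonrandom vector fields, independent of $t$, in a domain
$D\subset\bR^{d}$. Let $a,b$ be predictable in $(\omega,t)$ and Borel
in $x$, jointly, and satisfy \eqref{ell}. In $G=(0,1)\times D$
consider the It\^o equation
\begin{equation}\label{spde}
du=\Big[X_{i}(a^{ij}X_{j}u)+b^{i}X_{i}u+Z_{0}u
+\frac{1}{2}\sum_{k\geq1}Z_{k}^{2}u\Big]\,dt
+\sum_{k\geq1}Z_{k}u\,dw^{k}_{t}.
\end{equation}
A weak solution is a predictable $L_{2}(D)$-valued process such that
$u,Xu\in L_{2}(G)$ (a.s.) and \eqref{spde} holds when paired with any
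function in $C_{0}^{\infty}(D)$. Give $Z_{0}$ weight two and all other
fields weight one. The weight of a bracket is the sum of the weights
of its entries.

\begin{assumption}\label{ass full}
At every point of $D$, the space $\bR^{d}$ is spanned by the $X_{i}$
and those brackets of $X_{1},...,X_{d_{1}},Z_{0},...,Z_{d_{2}}$ that
have weight at most $r$ and contain at least one $X_{i}$.
\end{assumption}

\begin{theorem}\label{thm spde}
Let Assumption \ref{ass full} hold. There is a nonrandom
$\alpha=\alpha(d_{1},d_{2},r,\nu)>0$ such that, for any compact
$\Gamma\subset G$ and any weak solution of \eqref{spde}, with
probability one $u$ has a version satisfying \eqref{holder}. The
constant $N=N(\omega)<\infty$ is independent of $u$, $a$, and $b$.
\end{theorem}

\begin{remark}
Since $a$ is only measurable, it may depend on $u$ and $Xu$. Thus
both positive results apply to quasilinear equations. Further
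lower-order terms can be included, at the expense of $\alpha$, by
adding a variable $y$, the field $D_{y}$, and a large multiple of
$D_{y}^{2}$. Passing to $e^{y}u$ turns terms $cu$ and $X_{i}(c^{i}u)$
with bounded $c,c^{i}$, and $h^{k}(x)u\circ dw^{k}$ with smooth
$h^{k}$, into terms already present. Passing to $u+y$ does the same
for free terms $f+X_{i}f^{i}$ with bounded $f,f^{i}$.
\end{remark}

To prove Theorems \ref{thm det} and \ref{thm spde} we remove the drift
and the noise by a flow and follow a solution $p$ of the adjoint
equation, with $\int p\,dx=0$, through dyadic scales. At most scales
the rescaled fields are close to a model on a nilpotent group. At such
a scale a weighted $L_{2}$-norm of $p$ drops, unless it is already
comparable with the $L_{1}$-norm. When the two are comparable, the
positive and negative parts of $p$ cancel by a fixed fraction. At the
remaining scales we use no nondegeneracy at all. This is what allows
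us to handle every time point of a Wiener path simultaneously.

\mysection{Diffusions on nilpotent groups}
\label{sec group}

Let $\fg=\fg_{1}\oplus...\oplus\fg_{r}$ be a Lie algebra of dimension
$d_{0}$ such that $[\fg_{k},\fg_{l}]\subset\fg_{k+l}$, where
$\fg_{k}=0$ for $k>r$. Elements of $\fg_{k}$ have {\em weight\/} $k$.
Fix coordinates $\xi^{l}$ adapted to this decomposition, with weights
$\omega_{l}$. Put $Q=\sum\omega_{l}$,
$(\Delta_{\delta}\xi)^{l}=\delta^{\omega_{l}}\xi^{l}$, and
$$
|\xi|_{\fg}=\Big(\sum_{l}|\xi^{l}|^{2r!/\omega_{l}}\Big)^{1/(2r!)},
\quad\la\xi\ra=(1+|\xi|_{\fg}^{2r!})^{1/(2r!)},\quad
\cB_{R}=\{|\xi|_{\fg}\leq R\}.
$$
The Campbell--Hausdorff formula makes $\fg$ a group whose left and
right translations preserve Lebesgue measure. The left-invariant field
equal to $\eta$ at the origin is denoted by $\hat{\eta}$. It is
divergence free. If $\eta\in\fg_{k}$, its $l$th component is a
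homogeneous polynomial of weight $\omega_{l}-k$.

Call a continuous path
$\theta=(\theta_{1},...,\theta_{d_{1}}):[1/4,1]\to\fg^{d_{1}}$
{\em nondegenerate\/} if, on every subinterval, the vectors
$\theta_{i}(\tau)$ span $\fg$ modulo $[\fg,\fg]$. Call a set
$\cK\subset C([0,1],\fg^{d_{1}})$ {\em admissible\/} if it is bounded
in the uniform norm $\|\cdot\|_{\infty}$ and the restrictions of its
elements to $[1/4,1]$ lie in a compact set of nondegenerate paths.

By a {\em system\/} we mean fields $U=(U_{1},...,U_{d_{1}})$ of class
$\cC^{0}$ on $[0,1]\times\fg$ that vanish outside a bounded set. A
system has {\em size\/} $K\geq1$ if
$$
|U_{i}^{l}(\tau,\xi)|\leq K\la\xi\ra^{\omega_{l}-1},\qquad
\sum_{i}|\Div U_{i}|^{2}\leq1.
$$
It is {\em $\varepsilon$-close\/} to $\cK$ if, for some
$\theta\in\cK$, all $\xi$-derivatives of order at most $1/\varepsilon$
of $U_{i}(\tau)-\hat{\theta}_{i}(\tau)$ are bounded by $\varepsilon$
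on $[0,1]\times\cB_{1/\varepsilon}$.

Let $S_{s,t}(\xi,\cdot)$ be the transition probability of the
diffusion with generator $-U_{i}^{*}U_{i}$. With independent Wiener
processes $W^{i}$, its It\^o equation is
$$
d\xi_{\tau}=\sqrt{2}\,U_{i}\,dW^{i}_{\tau}
+\big[(DU_{i})U_{i}+(\Div U_{i})U_{i}\big]\,d\tau.
$$
We need two known facts about Wiener functionals. For the first see
\cite{Sh} or \cite{NP}. For the second see \cite{ABP} and Chapter 9 of
\cite{Bo}.

\begin{lemma}\label{lem known}
(i) A nonconstant element of a finite sum of Wiener chaoses has an
absolutely continuous law.

(ii) Let $\bR^{d_{0}}$-valued functionals $F_{k}$ converge to $F$ in
the Malliavin space $\mathbb{D}^{1,q}$ for every $q<\infty$. Let the
Malliavin matrix of $F$ be invertible on an event $E$. Then the
measure $\bP(E,F\in\cdot)$ is absolutely continuous, and the measures
$\bP(E,F_{k}\in\cdot)$ converge to it in variation.
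\end{lemma}

\begin{lemma}\label{lem tv}
Let $\cK$ be admissible and $1/4\leq s<t\leq1$. Let $U^{k}$ be systems
that are $\varepsilon_{k}$-close to $\cK$, where
$\varepsilon_{k}\to0$. Then there is an absolutely continuous
probability measure $\mu$ such that, along a subsequence,
$$
\sup_{\xi\in\cB_{R}}\|S^{k}_{s,t}(\xi,\cdot)-\mu_{\xi}\|_{1}\to0
\quad\forall R.
$$
Here $\mu_{\xi}$ is the left translate of $\mu$ by $\xi$.
\end{lemma}

Proof. Along a subsequence, the paths associated with $U^{k}$ converge
on $[1/4,1]$ to a nondegenerate path $\theta$. Let $g_{\tau}$ be the
diffusion with the fields $\hat{\theta}_{i}$ and $g_{s}=0$, and let
$\mu$ be the law of $g_{t}$. The diffusion started at $\xi$ is
$\xi g_{\tau}$.

{\em Step 1.} We show that the Malliavin matrix of $g_{t}$ is
invertible (a.s.). Put $A_{\tau}=\operatorname{Ad}g_{\tau}$. The
derivative of $g_{t}$ with respect to $dW^{i}_{\tau}$ is the right
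translate of $\sqrt{2}A_{\tau}\theta_{i}(\tau)$. Hence we need
$V_{t}=\fg$, where $V_{\tau}$ is the span of all
$A_{\sigma}\theta_{i}(\sigma)$ with $s\leq\sigma\leq\tau$.

Suppose that $\bP(V_{t}\ne\fg)>0$, and divide $[s,t]$ into $d_{0}$
equal parts. For one of them, say $[s',t']$, we have
$V_{s'}=V_{t'}\ne\fg$ with positive probability. The process
$A'_{\tau}=A_{s'}^{-1}A_{\tau}$, $\tau\geq s'$, is independent of
$A_{s'}^{-1}V_{s'}$. By Fubini's theorem there is a nonrandom linear
functional $\ell\ne0$ such that, with positive probability,
\begin{equation}\label{vanish}
\ell(A'_{\tau}\theta_{i}(\tau))=0\quad
\text{for all $i$ and all }\tau\in[s',t'].
\end{equation}
We have
$$
dA'_{\tau}=\sqrt{2}A'_{\tau}\ad\theta_{i}\,dW^{i}_{\tau}
+A'_{\tau}\sum_{i}(\ad\theta_{i})^{2}\,d\tau.
$$
Iteration of this equation terminates by nilpotency. So the left side
of \eqref{vanish} belongs to a finite sum of chaoses, and by Lemma
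\ref{lem known}(i) it vanishes almost surely.

Let $\fg^{(1)}=\fg$ and $\fg^{(n+1)}=[\fg,\fg^{(n)}]$. Take the
largest $n$ for which $\ell\ne0$ on $\fg^{(n)}$. Terms with $n$ or
more factors $\ad$ are annihilated by $\ell$. Therefore the component
of \eqref{vanish} in the chaos of order $n-1$ has, up to a constant
factor, the continuous kernel
$$
\ell\big(\ad\theta_{i_{1}}(\tau_{1})\cdots
\ad\theta_{i_{n-1}}(\tau_{n-1})\,\theta_{i}(\tau)\big),\quad
s'<\tau_{1}<...<\tau_{n-1}<\tau.
$$
This kernel must vanish. It is a multilinear function of its $n$
entries and depends on them only modulo $[\fg,\fg]$. Let the times run
through $n$ consecutive disjoint intervals and use the nondegeneracy
of $\theta$. We get $\ell=0$ on $\fg^{(n)}$, a contradiction.

{\em Step 2.} By Step 1, $\mu$ is absolutely continuous, so that
$\mu_{\xi}$ is continuous in $\xi$ in variation. It suffices to prove
that $S^{k}_{s,t}(\xi_{k},\cdot)\to\mu_{\xi}$ in variation whenever
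$\xi_{k}\to\xi$. Multiply $U^{k}$ and $\hat{\theta}$ by a cut-off
function equal to one on $\cB_{L+1}$. The coefficients of the
truncated equations converge uniformly with all their derivatives in
$\xi$. Hence the solutions converge uniformly in probability, and
their values at time $t$ converge in every $\mathbb{D}^{1,q}$.

On the event $E_{L}$ that $\xi g_{\tau}$ stays in $\cB_{L}$, the limit
and its Malliavin matrix coincide with those of $\xi g_{t}$. Also, the
probability that $E_{L}$ occurs and the truncation alters the $k$th
diffusion tends to zero. Lemma \ref{lem known}(ii) now gives
$$
\limsup_{k\to\infty}\|S^{k}_{s,t}(\xi_{k},\cdot)-\mu_{\xi}\|_{1}
\leq2(1-\bP(E_{L})).
$$
It remains to let $L\to\infty$. \qed

\mysection{Estimates at one scale}
\label{sec prelim}

Let $U$ be a system, let $a$ satisfy \eqref{ell}, and let $\beta$ be
measurable with $|\beta|\leq1$. On $[s,1]\times\fg$ consider
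\begin{equation}\label{dual}
\partial_{\tau}p=-U_{j}^{*}(a^{ij}U_{i}p-\beta^{j}p).
\end{equation}
Initial data are always square integrable with bounded support, and
solutions satisfy $p,Up\in L_{2}$. For $P\geq1$ set
$$
\|p\|_{(P)}=\|\la\xi\ra^{P}p\|_{2},\qquad
Tp(\xi)=2^{Q}p(\Delta_{2}\xi).
$$
In this section and the next, constants $N$ without listed arguments
depend only on $\fg,d_{1},\nu$.

\begin{lemma}\label{lem energy}
The Cauchy problem for \eqref{dual} has a unique solution. The
evolution preserves $\int p\,d\xi$ and nonnegativity, and does not
increase $\|p\|_{1}$. Moreover,
\begin{equation}\label{energy}
\|p_{t}\|_{2}^{2}+\int_{s}^{t}\|Up\|_{2}^{2}\,d\tau\leq
N\|p_{s}\|_{2}^{2}.
\end{equation}
If $U$ has size $K$, then
\begin{equation}\label{weighted}
\begin{split}
\|p_{t}\|_{(P)}^{2}+\int_{s}^{t}\|Up\|_{(P)}^{2}\,d\tau
&\leq N\|p_{s}\|_{(P)}^{2}+N(PK)^{2P}\int_{s}^{t}\|p\|_{2}^{2}\,d\tau\\
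&\leq N(PK)^{2P}\|p_{s}\|_{(P)}^{2}.
\end{split}
\end{equation}
\end{lemma}

Proof. Existence follows by adding a small multiple of the Laplacian
and taking a weak limit. Solutions have bounded support because $U$
does. For a smooth $\phi>0$, Lemma \ref{lem chain} gives
$$
\frac{d}{d\tau}\|\phi p\|_{2}^{2}+\nu\|\phi Up\|_{2}^{2}\leq
N\int p^{2}(\phi^{2}+|U\phi|^{2})\,d\xi.
$$
With $\phi=1$ we obtain \eqref{energy} and uniqueness. With
$\phi=\la\xi\ra^{P}$ we obtain \eqref{weighted}, because
$|U\la\xi\ra|\leq NK$ and
$P^{2}K^{2}\la\xi\ra^{2P-2}\leq\la\xi\ra^{2P}+(PK)^{2P}$.

The integral of $p$ is constant by the form of the equation. For
$\Phi(p)=(\sigma^{2}+p^{2})^{1/2}-\sigma$, the derivative of
$\int\Phi(p)\,d\xi$ is at most $N\int\Phi''(p)p^{2}\,d\xi$, which
tends to zero with $\sigma$. Thus $\|p\|_{1}$ does not increase. These
two facts imply that nonnegativity is preserved. \qed

For the unit matrix and $\beta=0$, the solution with $q_{s}=f$ is the
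density of $\int f(\xi)S_{s,t}(\xi,\cdot)\,d\xi$, as one sees by
testing with smooth solutions of the backward Kolmogorov equation. We
denote it by $S_{s,t}f$. Constants solve this equation, so $S_{s,t}$
is a contraction in $L_{\infty}$ as well as in $L_{1}$ and $L_{2}$.

\begin{lemma}\label{lem decay}
Let $\cK$ be admissible, $K,P\geq1$, and $0<\sigma<1/2$. There is
$\varepsilon>0$ such that, if $U$ has size $K$ and is
$\varepsilon$-close to $\cK$, then every solution of \eqref{dual} on
$[1/4,1]$ satisfies
$$
\|p_{\tau}\|_{2}\leq\sigma\|p_{1/4}\|_{(P)}
+\varepsilon^{-1}\|p_{1/4}\|_{1},\qquad1/4+\sigma^{2}\leq\tau\leq1.
$$
\end{lemma}

Proof. Otherwise, for $\varepsilon=1/k$ there are systems $U^{k}$,
coefficients, solutions $p^{k}$, and times $\tau_{k}$ violating the
estimate, with $\|p^{k}_{1/4}\|_{(P)}=1$. Then
$\|p^{k}_{\tau_{k}}\|_{2}>\sigma$, and \eqref{energy} forces
$\|p^{k}_{1/4}\|_{1}\to0$.

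Divide $[1/4,1/4+\sigma^{2}]$ into $L$ equal parts. Along a
subsequence, on one and the same part $[s,t]$ we have
$\int_{s}^{t}\|U^{k}p^{k}\|_{2}^{2}\,d\tau\leq N/L$. Omitting $k$, the
difference $e_{\tau}=p_{\tau}-S_{s,\tau}p_{s}$ satisfies
$$
\partial_{\tau}e=-U_{j}^{*}U_{j}e+U_{j}^{*}F^{j},\qquad
F^{j}=U_{j}p-a^{ij}U_{i}p+\beta^{j}p.
$$
Therefore
\begin{equation}\label{compare}
\|p^{k}_{t}-S^{k}_{s,t}p^{k}_{s}\|_{2}^{2}\leq
\int_{s}^{t}\|F\|_{2}^{2}\,d\tau\leq N/L.
\end{equation}
Note that this $N$ does not depend on how degenerate the system is on
$[s,t]$.

We claim that $\|S^{k}_{s,t}p^{k}_{s}\|_{2}\to0$ along the subsequence
from Lemma \ref{lem tv}. By \eqref{weighted}, the part of $p^{k}_{s}$
outside $\cB_{R}$ is small in $L_{2}$ for large $R$, uniformly in $k$.
So it is enough to consider $f_{k}=p^{k}_{s}I_{\cB_{R}}$. On functions
supported in $\cB_{R}$, the operator $f\mapsto S^{k}_{s,t}f-f*\mu$ has
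norm $o(1)$ in $L_{1}$ and at most two in $L_{\infty}$. Hence its norm
in $L_{2}$ is $o(1)$. Identifying $\mu$ with its density, we also have
$$
\|f_{k}*\mu\|_{2}\leq\|f_{k}\|_{1}\|\mu\wedge n\|_{2}
+\|f_{k}\|_{2}\|\mu-\mu\wedge n\|_{1}.
$$
Letting $k\to\infty$ and then $n\to\infty$ proves the claim.

Now \eqref{compare} and \eqref{energy} give $\sigma^{2}\leq N/L$,
which is false for large $L$. \qed

\begin{corollary}\label{cor LY}
There is $P_{0}=P_{0}(\fg,d_{1},\nu)$ with the following property. For
any admissible $\cK$, $K\geq1$, and $P\geq P_{0}$ there are $A\geq1$
and $\varepsilon>0$ such that, if $U$ has size $K$ and is
$\varepsilon$-close to $\cK$, and $p_{1/4}=Th$, then
$$
\|p_{1}\|_{(P)}\leq\max\big(e^{-P/4}\|h\|_{(P)},A\|h\|_{1}\big).
$$
\end{corollary}

Proof. We use the weighted inequality with a weight that is small near
the origin. Let $\phi=\phi(\xi)$ be a smooth nonnegative function that
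vanishes where $\la\xi\ra\leq4$, equals $\la\xi\ra^{P}$ where
$\la\xi\ra\geq5$, and is at most $\la\xi\ra^{P}$ everywhere. Then
$|U\phi|^{2}\leq N\phi^{2}+N(P,K)$. The computation in the proof of
Lemma \ref{lem energy} gives
$$
\|p_{1}\|_{(P)}^{2}\leq N\|\phi Th\|_{2}^{2}
+N(P,K)\Big(\|p_{1}\|_{2}^{2}+\int_{1/4}^{1}\|p\|_{2}^{2}\,d\tau\Big).
$$
Since $\la\xi\ra\leq1+\la\Delta_{2}\xi\ra/2$, we have
$\la\xi\ra\leq(2/3)\la\Delta_{2}\xi\ra$ where $\la\xi\ra\geq4$. Thus
$$
\|\phi Th\|_{2}^{2}\leq2^{Q}(2/3)^{2P}\|h\|_{(P)}^{2},\qquad
\|Th\|_{(P)}^{2}\leq2^{Q}\|h\|_{(P)}^{2}.
$$
Use \eqref{energy} for $\tau\leq1/4+\sigma^{2}$ and Lemma
\ref{lem decay} afterwards. The expression in large parentheses is at
most $N\sigma^{2}\|h\|_{(P)}^{2}+N\varepsilon^{-2}\|h\|_{1}^{2}$. As
$\log(3/2)>1/4$, it remains to take first $P_{0}$ large and then
$\sigma=\sigma(P,K)$ small. \qed

The next lemma produces the cancellation.

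\begin{lemma}\label{lem cancel}
Let $\cK$ be admissible, $K,A\geq1$, and $P\geq2Q$. There are an
integer $n_{*}\geq1$ and $\kappa,\varepsilon\in(0,1/2)$ with the
following property. Let $U$ have size $K$ and be $\varepsilon$-close
to $\cK$. Let $p$ solve \eqref{dual} on $[s,1]$, $s=4^{-n_{*}}$, with
$$
p_{s}=T^{n_{*}}h,\qquad\int h\,d\xi=0,\qquad
\|h\|_{(P)}\leq2A\|h\|_{1}.
$$
Then $\|p_{1}\|_{1}\leq(1-\kappa)\|h\|_{1}$.
\end{lemma}

Proof. We may assume that $h^{+}$ and $h^{-}$ have integral one. The
bound on $\|h\|_{(P)}$ gives $R$ such that the functions
$(h^{\pm}\wedge R)I_{\cB_{R}}$ have integrals at least $1/2$.
Normalizing them, we obtain probability densities $f^{\pm}$ supported
in $\cB_{R}$ with $f^{\pm}\leq2h^{\pm}$ and $f^{\pm}\leq2R$.

{\em Step 1.} There are $n_{*}$ and $\varepsilon$ such that
\begin{equation}\label{overlap}
\|S_{s,1}(\xi,\cdot)-S_{s,1}(\xi',\cdot)\|_{1}\leq1\quad
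\text{if }|\xi|_{\fg},|\xi'|_{\fg}\leq2^{-n_{*}}R.
\end{equation}
Indeed, suppose that \eqref{overlap} fails for $n_{*}=k$ and
$\varepsilon=1/k$, with a system $U^{k}$, a path $\theta^{k}\in\cK$,
and points $\xi_{k},\xi'_{k}\to0$. On $[4^{-k},1/4]$ run, with the
same Wiener process, the two diffusions starting at $\xi_{k},\xi'_{k}$
and the diffusion with the fields $\hat{\theta}^{k}$ starting at zero.
The suprema of the last processes are bounded in probability, since
$\cK$ is bounded. On every bounded set the coefficients of the three
equations are uniformly Lipschitz for large $k$ and differ by $o(1)$.
Hence at time $1/4$ the first two processes are bounded in probability
and their difference tends to zero in probability. The Markov property
and Lemma \ref{lem tv} on $[1/4,1]$ show that the left side of
\eqref{overlap} tends to zero along a subsequence, a contradiction.

{\em Step 2.} Let $f$ be either of $T^{n_{*}}f^{\pm}$. Put
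$q_{\tau}=S_{s,\tau}f$, and in this step let $p$ be the solution of
\eqref{dual} with $p_{s}=f$. We claim that
\begin{equation}\label{entropy}
\int\big[q_{1}\log(q_{1}/p_{1})-q_{1}+p_{1}\big]\,d\xi\leq N_{1},
\end{equation}
where $N_{1}$ depends only on $\fg,d_{1},\nu,K,P,R,n_{*}$.

Integrals are taken over a ball containing all supports. Set
$\bar{q}=q+\sigma$, $\bar{p}=p+\sigma$, $y=Uq/\bar{q}$, and
$z=Up/\bar{p}$. Since $q$ is bounded, Lemma \ref{lem chain} applies to
$\Phi=\bar{q}\log(\bar{q}/\bar{p})-q+p\geq0$. It yields
$$
\frac{d}{d\tau}\int\Phi\,d\xi=\int\bar{q}\,
\big(a^{ij}z_{i}-\beta^{j}p/\bar{p}-y_{j}\big)(y_{j}-z_{j})\,d\xi
\leq N\int\bar{q}\,(|y|^{2}+1)\,d\xi,
$$
where the terms linear in $z$ were absorbed by $-\nu|z|^{2}$. The same
lemma gives
$$
\int_{s}^{1}\!\!\int\bar{q}|y|^{2}\,d\xi d\tau=
\int\bar{q}_{s}\log\bar{q}_{s}\,d\xi-\int\bar{q}_{1}\log\bar{q}_{1}\,d\xi.
$$
As $\sigma\downarrow0$, the right side has a limit that does not
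exceed
$$
\log\|f\|_{\infty}+\int q_{1}^{1/2}\,d\xi\leq\log\|f\|_{\infty}+
\|q_{1}\|_{(P)}^{1/2}\Big(\int\la\xi\ra^{-2P/3}\,d\xi\Big)^{3/4}.
$$
This is bounded by \eqref{weighted}, and \eqref{entropy} follows from
Fatou's lemma.

{\em Step 3.} Let $p^{\pm},q^{\pm}$ be the functions of Step 2 at time
one. By \eqref{overlap}, $\int q^{+}\wedge q^{-}\,d\xi\geq1/2$. Put
$L=1+8N_{1}$. By \eqref{entropy}, the integral of $q^{\pm}$ over
$\{p^{\pm}<e^{-L}q^{\pm}\}$ is at most $1/8$. Hence
$\int p^{+}\wedge p^{-}\,d\xi\geq e^{-L}/4$. At time one, the
solutions starting from $T^{n_{*}}h^{\pm}$ are probability densities
that dominate $p^{\pm}/2$. The $L_{1}$-norm of their difference is
therefore at most $2(1-e^{-L}/8)$. \qed

\mysection{The main estimate}
\label{sec estimate}

Here we consider, in an open set $G$, the equation
\begin{equation}\label{eqv}
\partial_{t}v=Y_{i}(a^{ij}Y_{j}v)+b^{i}Y_{i}v,\qquad Y_{i}\in\cC^{0}.
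\end{equation}
Fix a closed cylinder $\Pi\subset G$, the product of an interval
$[T_{1},T_{2}]$ and a ball. Let $\Pi_{k}$ be the set of
$z=(t_{0},x_{0})\in\Pi$ with $t_{0}\in2^{-k}\bZ$.

A linear map $\lambda$ from $\fg$ to smooth vector fields on $\bR^{d}$
is a {\em partial homomorphism\/} if
$\lambda[\xi,\eta]=[\lambda\xi,\lambda\eta]$ whenever $\xi\in\fg_{k}$,
$\eta\in\fg_{l}$, and $k+l\leq r$. Suppose that for each
$z\in\bigcup_{k}\Pi_{k}$ we are given such a map $\lambda$ and a
continuous path $\theta:[0,T_{1})\to\fg^{d_{1}}$. Their dependence on
$z$ is not displayed. Put
$$
R_{i}(\tau)=Y_{i}(t_{0}-\tau)-\lambda\theta_{i}(\tau),\qquad
\theta^{(n)}(\tau)=2^{-n}\Delta_{2^{n}}\theta(4^{-n}\tau),
$$
where $\theta^{(n)}$ is considered on $[0,1]$.

\begin{assumption}\label{ass general}
(i) Uniformly in $z$, the fields $\lambda\xi$ with $|\xi|\leq1$ are
bounded in every $C^{k}(\bR^{d})$, and the map
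$\xi\mapsto(\lambda\xi)(x_{0})$ has a bounded right inverse.

(ii) There are constants $C_{0},C_{1},...$ such that the following
holds for any integers $B,k\geq1$, any $\varepsilon>0$, and all large
$M$. If $z\in\Pi_{BM}$, $M\leq n\leq2M$, and $\tau\leq4^{-n}$, then
$$
|\theta(\tau)|\leq C_{0},\quad
\|R_{i}(\tau)\|_{C^{k}}\leq C_{k}2^{-n(r-1)},\quad
|R_{i}(\tau,x_{0})|\leq\varepsilon2^{-n(r-1)}.
$$

(iii) For any integer $B\geq1$ and any $\eta>0$ there is an admissible
set $\cK=\cK(B,\eta)$ such that, for any $\varepsilon>0$, all large
$M$, and all $z\in\Pi_{BM}$,
$$
\sum_{n=M}^{2M}I_{\operatorname{dist}(\theta^{(n)},\cK)>\varepsilon}
\log(3+\|\theta^{(n)}\|_{\infty})\leq\eta M.
$$
\end{assumption}

Constants $C$, and the meaning of ``large $M$'', may depend on all of
these data. They never depend on $v,a,b$, or $z$.

\begin{theorem}\label{thm general}
Under Assumption \ref{ass general}, weak solutions of \eqref{eqv}
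satisfy $\|v\|_{C^{\alpha}(\Pi)}\leq C\|v\|_{L_{2}(G)}$. The exponent
$\alpha>0$ depends only on $\fg,d_{1},\nu$, and the sets
$\cK(B,\eta)$.
\end{theorem}

We begin by lifting the equation to $\fg$. Set
$\pi(\xi)=\exp(\lambda\xi)x_{0}$, and let $\pi'$ be the orthogonal
projection onto the kernel of $D\pi(0)$. By (i), $\Psi=(\pi,\pi')$ is
a diffeomorphism on a neighborhood of zero. This neighborhood and the
bounds on the derivatives of $\Psi^{\pm1}$ are independent of $z$. In
particular, $D\pi$ has there a smooth right inverse $\varsigma(\xi)$
with uniform bounds.

\begin{lemma}\label{lem lift}
For sufficiently small $\rho_{0}>0$ there are fields
$\tilde{Y}_{i}(\tau)$ supported in $\cB_{2\rho_{0}}$ such that
$D\pi\,\tilde{Y}_{i}(\tau)=Y_{i}(t_{0}-\tau)\circ\pi$ in
$\cB_{\rho_{0}}$. Set
$$
U^{(n)}_{i}(\tau,\xi)=2^{-n}\Delta_{2^{n}}
\tilde{Y}_{i}(4^{-n}\tau,\Delta_{2^{-n}}\xi),\qquad0\leq\tau\leq1.
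$$
For any $B$, all large $M$, $z\in\Pi_{BM}$, and $M\leq n\leq2M$:

(a) $\|\tilde{Y}_{i}(\tau)\|_{C^{1}}\leq C$ for $\tau\leq4^{-M}$;

(b) $U^{(n)}$ has size $N(1+\|\theta^{(n)}\|_{\infty})$;

(c) for any $k,R$, the $C^{k}(\cB_{R})$-norm of
$U_{i}^{(n)}(\tau)-\hat{\theta}_{i}^{(n)}(\tau)$ is at most
$o(1)(1+\|\theta^{(n)}\|_{\infty})$ as $M\to\infty$, uniformly in
$z,n,\tau$.
\end{lemma}

Proof. Put $E_{\eta}=(\lambda\eta)\circ\pi-D\pi\,\hat{\eta}$. Let
$\eta\in\fg_{k}$, and give a real parameter $s$ weight $k$. For smooth
$f$, the functions $f(\exp(s\lambda\eta)\pi(\xi))$ and
$f(\pi(\xi\cdot s\eta))$ have the Taylor series
$e^{\lambda\xi}e^{s\lambda\eta}f(x_{0})$ and
$e^{\lambda(\xi\cdot s\eta)}f(x_{0})$ in $(\xi,s)$. By the
Campbell--Hausdorff formula these agree up to weight $r$. Taking the
coefficient of $s$, we see that the Taylor series of $E_{\eta}$
contains only monomials of weight at least $r+1-k$.

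Let $\chi$ be a cut-off function supported in $\cB_{2\rho_{0}}$ and
equal to one on $\cB_{\rho_{0}}$. Define
$$
\tilde{Y}_{i}=\chi\big(\hat{\theta}_{i}+\varsigma E_{\theta_{i}}
+\varsigma R_{i}\circ\pi\big).
$$
This is a lift, and (a) follows from (ii). In particular,
$\Div U^{(n)}_{i}=O(\delta)$, where $\delta=2^{-n}$.

After rescaling, the first term in parentheses becomes
$\hat{\theta}^{(n)}_{i}$. The component of
$\theta_{i}(\delta^{2}\tau)$ in $\fg_{k}$ is $\delta^{k-1}$ times that
of $\theta^{(n)}_{i}(\tau)$. Its contribution to the $l$th component
of the second term is therefore at most
$$
C\|\theta^{(n)}\|_{\infty}\delta^{k-\omega_{l}}
(\delta|\xi|_{\fg})^{r+1-k}\leq C\|\theta^{(n)}\|_{\infty}
(\delta\la\xi\ra)^{r+1-\omega_{l}}\la\xi\ra^{\omega_{l}-1}.
$$
By (ii), the $l$th component of the third term is at most
$\delta^{r-\omega_{l}}(o(1)+C\delta|\xi|_{\fg})$. On the support of
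$U^{(n)}$ we have $\delta\la\xi\ra\leq3\rho_{0}$. This gives (b) if
$\rho_{0}$ is small. On a fixed $\cB_{R}$, Taylor's formula shows in
the same way that the second and third terms are
$O(\delta)\|\theta^{(n)}\|_{\infty}$ and $o(1)$ together with their
derivatives. This is (c). \qed

Take $\rho_{0}$ so small that $(t_{0}-\tau,\pi(\xi))$ stays in a fixed
compact subset of $G$ for $\xi\in\cB_{2\rho_{0}}$ and small $\tau$.
Pull-back of distributions by a submersion intertwines a field with
its lift. Hence $\tilde{v}(\tau,\xi)=v(t_{0}-\tau,\pi(\xi))$
satisfies in $\cB_{\rho_{0}}$
\begin{equation}\label{lifted}
-\partial_{\tau}\tilde{v}=-\tilde{Y}_{i}^{*}(\tilde{a}^{ij}
\tilde{Y}_{j}\tilde{v})+\beta^{j}\tilde{Y}_{j}\tilde{v},\qquad
\beta^{j}=\tilde{b}^{j}-\tilde{a}^{ij}\Div\tilde{Y}_{i},
\end{equation}
where $\tilde{a},\tilde{b}$ are defined in the same way as
$\tilde{v}$. Outside $\cB_{\rho_{0}}$ let $\tilde{a}$ be the unit
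matrix and $\beta=0$. The adjoint equation is
\begin{equation}\label{adjoint}
\partial_{\tau}p=-\tilde{Y}_{j}^{*}(\tilde{a}^{ij}\tilde{Y}_{i}p
-\beta^{j}p).
\end{equation}

\begin{lemma}\label{lem window}
For every integer $B\geq3$ there is $\alpha_{0}\in(0,1]$, depending
only on $B,\fg,d_{1},\nu$, and the sets $\cK(B,\eta)$, such that the
following holds for all large $M$ and $z\in\Pi_{BM}$. Let $p$ solve
\eqref{adjoint}, where $p_{0}$ is supported in $\cB_{4^{-M}}$ and
\begin{equation}\label{data}
\int p_{0}\,d\xi=0,\qquad\|p_{0}\|_{1}\leq2,\qquad
\|p_{0}\|_{2}\leq2^{(B-2)M}.
\end{equation}
Then
\begin{equation}\label{L1}
\|p_{4^{-M}}\|_{1}\leq2^{-\alpha_{0}M}.
\end{equation}
Furthermore, there is $\tau_{*}\leq4^{-M}$ such that
\begin{equation}\label{L2}
\|p_{\tau_{*}}\|_{2}\leq C(B)2^{QM}
\max\big(\|p_{4^{-2M}}\|_{1},2^{-BM}\big),
\end{equation}
\begin{equation}\label{tail}
\int_{0}^{\tau_{*}}\!\!\int_{|\xi|_{\fg}\geq2^{-M/2}}
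(p^{2}+|\tilde{Y}p|^{2})\,d\xi d\tau\leq2^{-2BM}.
\end{equation}
\end{lemma}

Proof. The function
$p^{(n)}(\tau,\xi)=2^{-nQ}p(4^{-n}\tau,\Delta_{2^{-n}}\xi)$ solves an
equation \eqref{dual} with the system $U^{(n)}$. Its coefficient
$\beta$ is $O(2^{-n})$. Let $h_{n}$ be the value of $p^{(n)}$ at time
one. Then its value at time $4^{-k}$ is $T^{k}h_{n+k}$.

{\em Step 1. Choice of constants.} Let $P=P_{0}+64B+2Q$. By
\eqref{weighted} and Lemma \ref{lem lift}(b), there is
$c=c(P,\fg,d_{1},\nu)\geq16$ such that
\begin{equation}\label{crude}
\|h_{n}\|_{(P)}\leq(3+\|\theta^{(n)}\|_{\infty})^{c}
\min\big(\|h_{n+1}\|_{(P)},\|p^{(n)}_{0}\|_{(P)}\big).
\end{equation}
Take $\cK=\cK(B,1/c)$. Choose $K$ so that $U^{(n)}$ has size $K$
whenever $\operatorname{dist}(\theta^{(n)},\cK)\leq1$. Take $A$ from
Corollary \ref{cor LY} and then $n_{*},\kappa$ from Lemma
\ref{lem cancel}.

By Lemma \ref{lem lift}(c) there is $\varepsilon\in(0,1)$ such that,
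for large $M$, both results apply to $U^{(n)}$ whenever
$\operatorname{dist}(\theta^{(n)},\cK)\leq\varepsilon$. Call such $n$
{\em good\/} and the other $n\in[M,2M]$ {\em bad}. By (iii), there are
at most $M/16$ bad indices, and the product over them of the factors
$(3+\|\theta^{(n)}\|_{\infty})^{c}$ is at most $e^{M}$.

For $n\leq2M$ the function $p_{0}^{(n)}$ is supported in $\cB_{1}$, so
that
\begin{equation}\label{start}
\|p^{(n)}_{0}\|_{(P)}\leq2^{P+(B-2)M}.
\end{equation}
Whether $2M$ is good or bad, \eqref{crude} gives
$\|h_{2M}\|_{(P)}\leq2^{BM}$ for large $M$.

{\em Step 2. Counting.} Put
$$
m_{n}=\max(\|h_{n}\|_{1},2^{-BM}),\qquad
y_{n}=\log^{+}\frac{\|h_{n}\|_{(P)}}{Am_{n}}.
$$
We have $m_{n}\leq m_{n+1}\leq2$. Call a good $n\in[M,2M)$
{\em regular\/} if $\|h_{n}\|_{(P)}\leq Am_{n+1}$. Consider the number
$$
y_{n}-y_{n+1}-\log(m_{n+1}/m_{n}).
$$
It is nonpositive if $n$ is regular. By Corollary \ref{cor LY} it is
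at most $-P/4$ if $n$ is good but not regular. By \eqref{crude} it is
at most $c\log(3+\|\theta^{(n)}\|_{\infty})$ if $n$ is bad. Summing
over $n$, we find that the number of good indices that are not regular
is at most
$$
\frac{4}{P}\big(y_{2M}+M+\log(m_{2M}/m_{M})\big)\leq\frac{16BM}{P}
\leq\frac{M}{4}.
$$
Hence at least $11M/16$ indices are regular.

{\em Step 3. Proof of \eqref{L1}.} We may assume that
$\|h_{M}\|_{1}>2^{-BM}$, so that $m_{n}=\|h_{n}\|_{1}$. For large $M$
there are at least $M/2$ regular $n$ such that $n-n_{*}\geq M$ is
good. For each of them
$$
m_{n-n_{*}}\leq(1-\kappa)m_{n+1}.
$$
Indeed, either $m_{n}\leq m_{n+1}/2$, or
$\|h_{n}\|_{(P)}\leq2Am_{n}$ and Lemma \ref{lem cancel} applies to
$p^{(n-n_{*})}$. At least $M/(2n_{*}+2)$ of these $n$ lie in one
residue class modulo $n_{*}+1$. Therefore
$m_{M}\leq2(1-\kappa)^{M/(2n_{*}+2)}$, which gives \eqref{L1}.

{\em Step 4.} Take any regular $n$ and put $\tau_{*}=4^{-n}$. Then
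$\|p_{\tau_{*}}\|_{2}=2^{nQ/2}\|h_{n}\|_{2}\leq2^{QM}Am_{2M}$, which
is \eqref{L2}. After rescaling, the region in \eqref{tail} lies in
$\{\la\xi\ra\geq2^{M/2}\}$. By \eqref{weighted} and \eqref{start}, the
integral in \eqref{tail} is at most $C(B)2^{(2Q+2B-P)M}$. This is less
than $2^{-2BM}$ for large $M$. \qed

\medskip
{\bf Proof of Theorem \ref{thm general}}. Let $\|v\|_{L_{2}(G)}=1$.
By Lemma \ref{lem chain} and the usual cut-off argument, $v$ is
continuous in $t$ with values in $L_{2}$, locally in $G$. On compact
subsets of $G$, the $L_{2}$-norms of $v(t,\cdot)$ and the space-time
$L_{2}$-norm of $Yv$ are bounded by $C$.

Let $\rho_{M}=2^{-3rM}$, and let $v_{M}$ be the standard mollification
of $v$ in $x$ at radius $\rho_{M}$. The above bounds and the equation
imply that in $\Pi$, for large $M$,
\begin{equation}\label{moll}
|v_{M}|\leq C\rho_{M}^{-d_{0}},\quad
|v_{M}(t,x)-v_{M}(s,y)|\leq C\rho_{M}^{-d_{0}-1}(|t-s|^{1/2}+|x-y|).
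\end{equation}
Here we used that $d\leq d_{0}$. Set $B=6r(d_{0}+1)+2$ and take
$\alpha_{0}$ from Lemma \ref{lem window}. We claim that
\begin{equation}\label{claim}
|v_{M}(z)-v_{M+1}(z)|\leq C2^{-\alpha_{0}M/2},\qquad z\in\Pi_{BM}.
\end{equation}

The difference in \eqref{claim} equals
$\int v(t_{0},x)\varphi(x)\,dx$, where $\varphi$ is supported within
distance $\rho_{M}$ of $x_{0}$, has integral zero, and satisfies
$\|\varphi\|_{1}\leq2$ and $|\varphi|\leq C\rho_{M}^{-d}$. Let
$\varphi'$ be the uniform probability density on the ball of radius
$\rho_{M}$ in the kernel of $D\pi(0)$. Near the origin put
$$
p_{0}=\varphi(\pi)\varphi'(\pi')|\det D\Psi|,
$$
and let $p_{0}=0$ elsewhere. Then the difference equals
$\int\tilde{v}(0,\xi)p_{0}(\xi)\,d\xi$. The function $p_{0}$ is
supported in $\{|\xi|\leq C\rho_{M}\}\subset\cB_{4^{-M}}$ and
satisfies \eqref{data}. Hence the solution of \eqref{adjoint}
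satisfies \eqref{L1}.

Now take an integer $L\geq2Q/\alpha_{0}$ and put $M'=[M/L]$,
$B'=2LB$. Then $2M'\leq M\leq2LM'$, so the hypotheses of Lemma
\ref{lem window} also hold with $B',M'$, for the same $z$ and $p$. By
\eqref{L2} and \eqref{L1} there is $\tau_{*}\leq4^{-M'}$ with
$$
\|p_{\tau_{*}}\|_{2}\leq C2^{QM'-\alpha_{0}M}\leq C2^{-\alpha_{0}M/2},
$$
for which \eqref{tail} holds with $B',M'$.

Let $\zeta$ be a cut-off function supported inside $\cB_{\rho_{0}}$
and equal to one near zero. By \eqref{lifted}, \eqref{adjoint}, and
Lemma \ref{lem chain},
$$
\frac{d}{d\tau}\int\zeta\tilde{v}p\,d\xi=\int\big[p\,\tilde{a}^{ij}
\tilde{Y}_{j}\tilde{v}\,\tilde{Y}_{i}\zeta-\tilde{v}\,(\tilde{a}^{ij}
\tilde{Y}_{i}p-\beta^{j}p)\tilde{Y}_{j}\zeta\big]\,d\xi.
$$
The integrand on the right vanishes near zero. By \eqref{tail}, the
integral of the right side over $(0,\tau_{*})$ is at most
$C2^{-B'M'}\leq C2^{-M}$ in absolute value. Together with the bound
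for $p_{\tau_{*}}$ this proves \eqref{claim}.

By \eqref{moll} and the choice of $B$, estimate \eqref{claim} extends
to all $z\in\Pi$. So $v$ has a continuous version and
$|v-v_{M}|\leq C2^{-\alpha_{0}M/2}$ in $\Pi$. If $z,z'\in\Pi$ and
$|z-z'|\leq2^{-BM}$, then \eqref{moll} gives
$|v(z)-v(z')|\leq C2^{-\alpha_{0}M/2}$. This proves the theorem with
$\alpha=\alpha_{0}/(2B)$. \qed

\mysection{Proof of Theorems \protect\ref{thm det} and
\protect\ref{thm spde}}
\label{sec proofs}

In both proofs $\fg$ is the free Lie algebra on finitely many weighted
generators, modulo the brackets of weight greater than $r$. Any
assignment of vector fields to the generators extends to a partial
homomorphism.

\medskip
{\bf Proof of Theorem \ref{thm det}}. Put $\gamma=(r-1)/2$. Let
$\psi_{t}$ be the flow of $-X_{0}$. Then
$\psi_{t}(x)-x\in\cC^{\gamma\vee1}$. The function
$v(t,x)=u(t,\psi_{t}(x))$ solves an equation \eqref{eqv} with the
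fields $Y_{i}=\psi_{t}^{*}X_{i}\in\cC^{\gamma}$, which again satisfy
Assumption \ref{ass step}. The change of variables is bi-Lipschitz.
So it suffices to verify Assumption \ref{ass general} in an arbitrary
closed cylinder of the new domain.

For integers $0\leq l<\gamma$ take generators $e_{il}$ of weight
$2l+1$, and set $\lambda e_{il}=\partial_{t}^{l}Y_{i}(t_{0})$.
Condition (i) follows from Assumption \ref{ass step} and compactness.
Let $\varsigma_{0}$ be the right inverse in (i), and define
$$
\vartheta_{i}(\tau)=\sum_{l<\gamma}\frac{(-\tau)^{l}}{l!}e_{il},\qquad
R'_{i}(\tau)=Y_{i}(t_{0}-\tau)-\lambda\vartheta_{i}(\tau),
$$
$$
\theta_{i}(\tau)=\vartheta_{i}(\tau)+\varsigma_{0}R'_{i}(\tau,x_{0}).
$$
By Taylor's formula, $R'_{i}(\tau)=O(\tau^{\gamma})$ in every $C^{k}$.
The same is then true of $R_{i}(\tau)$, and $R_{i}(\tau,x_{0})=0$.
This gives (ii).

We have $\vartheta^{(n)}=\vartheta$. The functions
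$2^{n(r-1)}R'_{i}(4^{-n}\tau,x_{0})$ are bounded in $C^{1/2}[0,1]$.
Hence
$$
\theta^{(n)}=\vartheta+c_{n}+O(2^{-n}),
$$
where $c_{n}$ belongs to a fixed closed ball of
$C^{1/2}([0,1],\fg_{r}^{d_{1}})$. No generator has weight $r$, so
$\fg_{r}\subset[\fg,\fg]$. Also, on any interval the
$\vartheta_{i}(\tau)$ span the same space as the generators.
Therefore the paths $\vartheta+c$, with $c$ in that ball, form an
admissible set. For this set and large $M$ the sum in (iii) is zero.
\qed

\medskip
{\bf Proof of Theorem \ref{thm spde}}. {\em Step 1. Removing the
noise.} Take $\zeta\in C_{0}^{\infty}(D)$ equal to one on an open set
$D'$ with $\Gamma\subset(0,1)\times D'$. After changing the fields
away from the support of $\zeta$, we may assume that they are in
$C_{0}^{\infty}(\bR^{d})$. Write $w^{0}_{t}=t$, and let $\psi_{t}$ be
the stochastic flow of
$$
d\psi_{t}=-\sum_{k\geq0}Z_{k}(\psi_{t})\circ dw^{k}_{t}.
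$$
Almost surely, $\psi_{t}$ and $\psi_{t}^{-1}$ are smooth in $x$, equal
the identity outside a fixed ball, and are $1/3$-H\"older continuous
in $t$ together with their derivatives (see \cite{Ku}).

We apply to $v=(\zeta u)\circ\psi_{t}$ the It\^o--Wentzell formula for
distribution-valued processes, as in Sections 4--7 of \cite{Kr2}. All
terms containing the $Z_{k}$ cancel, except those in which $\zeta$ is
differentiated. These vanish on $G'=\{(t,x):\psi_{t}(x)\in D'\}$. A
stochastic integral is almost surely constant on every rational
interval on which its integrand vanishes. Using a countable dense set
of test functions, we conclude that almost surely $v$ is a weak
solution of \eqref{eqv} in $G'$. Here $Y_{i}=\psi_{t}^{*}X_{i}$, and
$a,b$ are composed with $\psi_{t}$.

It remains to verify Assumption \ref{ass general}, almost surely in
all closed cylinders of $G'$, with nonrandom sets $\cK(B,\eta)$ that
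depend only on $B,\eta,d_{1},d_{2},r$. Indeed, the return from $v$ to
$u$ only divides the exponent by three.

{\em Step 2. The expansion.} Fix a dyadic rational $t_{0}\in(0,1)$ and
put $\check{w}^{k}_{\tau}=w^{k}_{t_{0}}-w^{k}_{t_{0}-\tau}$. The
inverse flow
$\check{\psi}_{\tau}=\psi_{t_{0}-\tau}\circ\psi_{t_{0}}^{-1}$
satisfies (see \cite{Ku})
$$
d\check{\psi}_{\tau}=\sum_{k\geq0}Z_{k}(\check{\psi}_{\tau})\circ
d\check{w}^{k}_{\tau},\qquad
d\check{\psi}_{\tau}^{*}X=\sum_{k\geq0}\check{\psi}_{\tau}^{*}[Z_{k},X]
\circ d\check{w}^{k}_{\tau}.
$$
For a word $\mathbf{k}=(k_{1},...,k_{l})$ let $|\mathbf{k}|$ be its
length plus its number of zeros. Set
$$
X_{i\mathbf{k}}=\ad Z_{k_{1}}\cdots\ad Z_{k_{l}}X_{i},\qquad
I_{\mathbf{k}}(\tau)=\int_{0<\tau_{1}<...<\tau_{l}<\tau}
\circ d\check{w}^{k_{1}}_{\tau_{1}}\cdots\circ
d\check{w}^{k_{l}}_{\tau_{l}},
$$
with $I_{\emptyset}=1$. Iterate the equation for
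$\check{\psi}^{*}_{\tau}X_{i}$ and use the Burkholder--Davis--Gundy
inequality in Sobolev spaces. This gives the stochastic Taylor
estimate
\begin{equation}\label{taylor}
\bE\sup_{\tau\leq4^{-n}}\Big\|\check{\psi}_{\tau}^{*}X_{i}
-\sum_{|\mathbf{k}|<r}I_{\mathbf{k}}(\tau)X_{i\mathbf{k}}
\Big\|_{C^{k}}^{q}\leq C(k,q)2^{-nrq}
\end{equation}
for all $k,q$ and $4^{-n}\leq t_{0}$.

Take generators $e_{i\mathbf{k}}$, $|\mathbf{k}|<r$, of weight
$1+|\mathbf{k}|$. Put
$$
\lambda e_{i\mathbf{k}}=\psi_{t_{0}}^{*}X_{i\mathbf{k}},\qquad
\theta_{i}(\tau)=\sum_{|\mathbf{k}|<r}I_{\mathbf{k}}(\tau)
e_{i\mathbf{k}}.
$$
Since $\ad Z_{k}$ is a derivation, each bracket in Assumption
\ref{ass full} is a linear combination of brackets of the
$X_{i\mathbf{k}}$ of the same weight. This gives (i).

Next, $Y_{i}(t_{0}-\tau)=\psi_{t_{0}}^{*}\check{\psi}^{*}_{\tau}X_{i}$,
and there are at most $2^{BM}$ values of $t_{0}$ to consider. Apply
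\eqref{taylor} with large $q$, Chebyshev's inequality, and the
Borel--Cantelli lemma. In the range of (ii) we obtain
$\|R_{i}(\tau)\|_{C^{k}}\leq C(\omega,k)2^{-n(r-1/2)}$ for large $M$.
In the same way $|I_{\mathbf{k}}(\tau)|\leq1$ there. Thus (ii) holds.

{\em Step 3. Nondegeneracy.} Let $\cT$ be the free associative algebra
on letters $\epsilon_{0},...,\epsilon_{d_{2}}$, modulo the words of
weight at least $r$. Its $\ell_{1}$-norm is submultiplicative. Let
$I^{n}_{\sigma,\tau}\in\cT$ be the element whose coefficients are the
iterated integrals over $[\sigma,\tau]$ of time and of the Wiener
process $2^{n}\check{w}^{k}_{4^{-n}\tau}$, $k\geq1$. The coefficients
of $\theta^{(n)}_{i}(\tau)$ are those of $I^{n}_{0,\tau}$. By Chen's
identity, $I^{n}_{0,\tau}=I^{n}_{0,\sigma}I^{n}_{\sigma,\tau}$, and
these elements are invertible because their constant terms equal one.
The paths
$$
J_{n}(\tau)=I^{n}_{1/4,\tau},\qquad1/4\leq\tau\leq1,
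$$
are independent and identically distributed.

Almost surely $J_{n}$ spans $\cT$ on every subinterval. To see this,
fix a rational $\sigma$. By Blumenthal's law, the intersection over
$t>\sigma$ of the spans of
$\{I^{n}_{\sigma,\tau}:\sigma\leq\tau\leq t\}$ is nonrandom. If a
linear functional $\ell$ vanishes on it, then
$\ell(I^{n}_{\sigma,\tau})=0$ up to a stopping time greater than
$\sigma$. The martingale part of this process gives
$\ell(I^{n}_{\sigma,\tau}\epsilon_{k})=0$ for $k\geq1$. The
Stratonovich correction then vanishes, and the drift gives the same
for $k=0$. We repeat the argument and finally set $\tau=\sigma$. It
follows that $\ell$ vanishes on every word, so $\ell=0$.

Consequently, for any $\varepsilon_{0}>0$ there is a compact set
$\cK_{0}$ of paths spanning $\cT$ on every subinterval such that
$\bP(J_{n}\notin\cK_{0})\leq\varepsilon_{0}$. For $L>0$, let $\cK$
consist of the continuous paths
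$\theta_{i}=\sum I_{\mathbf{k}}e_{i\mathbf{k}}$ on $[0,1]$ such that
$$
I_{\emptyset}\equiv1,\qquad\log(3+\|\theta\|_{\infty})\leq L,\qquad
I(1/4)^{-1}I|_{[1/4,1]}\in\cK_{0}.
$$
This set is admissible.

{\em Step 4. Most scales are good.} Here constants $N$ depend only on
$d_{1},d_{2},r$. Put $K_{n}=\sup|J_{n}|\geq1$. By Chen's identity and
scaling,
$$
\sup_{\tau\leq1}|I^{n}_{0,\tau}|\leq\prod_{l\geq0}(1+2^{-l}K_{n+l}).
$$
Use $\log(1+x)\leq Nx^{1/(2r)}$ and the Cauchy--Schwarz inequality to
get
$$
\Sigma:=\sum_{n=M}^{2M}\log^{2}(3+\|\theta^{(n)}\|_{\infty})\leq
N\sum_{n=M}^{2M}\sum_{l\geq0}2^{-l/(2r)}K_{n+l}^{1/r}
=\sum_{n\geq M}c_{n}K_{n}^{1/r}.
$$
The numbers $c_{n}$ are nonrandom, $c_{n}\leq N$, and
$\sum c_{n}\leq NM$. The $L_{q}(\Omega)$-norm of $K_{n}$ is at most
$Nq^{(r-1)/2}$, so $K_{n}^{1/r}$ has all exponential moments. By
independence and Jensen's inequality,
$\bE e^{\Sigma}\leq e^{N_{2}M}$. Hence $\Sigma\leq(N_{2}+B)M$ outside
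an event of probability $e^{-BM}$.

Given $B$ and $\eta$, set $\eta'=\eta^{2}/(2N_{2}+2B)$. Choose
$L^{2}=(N_{2}+B)/\eta'$, and choose $\varepsilon_{0}$ so that
$4\varepsilon_{0}^{\eta'}\leq e^{-B}$. The probability that
$J_{n}\notin\cK_{0}$ for more than $\eta'M$ indices $n\in[M,2M]$ is at
most $2^{M+1}\varepsilon_{0}^{\eta'M}\leq e^{-BM}$.

Outside the two exceptional events, $\theta^{(n)}\notin\cK$ for at
most $2\eta'M$ indices. The sum in (iii) is then at most
$(2\eta'M\Sigma)^{1/2}\leq\eta M$. The paths $\theta$ do not depend on
$x_{0}$, and $\sum_{M}2^{BM}e^{-BM}<\infty$. The Borel--Cantelli lemma
gives (iii), simultaneously for all $B$ and all rational $\eta$. \qed

\mysection{Proof of Theorem \protect\ref{thm example}}
\label{sec example}

It suffices to take $d=3$. For larger $d$ one adds coordinate fields
and lets $u$ be independent of the new variables. Write points as
$x=(z,x^{1},x^{2})$, and put $\tau=1/2-t$.

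The diffusion associated with the equation will remember a sign, which
is stored alternately in $x^{1}$ and $x^{2}$. While one of these
coordinates holds the sign, the coefficient $a$ gives $z$ a small bias
in the corresponding direction. The other coordinate adds up the
normalized increments of $z$ over many scales. In this way it recovers
the sign by a majority vote.

{\em Step 1. The coefficients.} Let $n_{0}$ be a large integer. For
$n\geq n_{0}$ set
$$
\tau_{n}=\exp(-n^{10}),\qquad\varrho_{n}=n\exp(-r(n-1)^{10}/2).
$$
Thus $\varrho_{n+1}=(n+1)\tau_{n}^{r/2}\leq\varrho_{n}$. Let
$[n]\in\{1,2\}$ have the parity of $n$. Take
$\chi_{n}\in C_{0}^{\infty}(\tau_{n+1},\tau_{n})$ such that
$0\leq\chi_{n}\leq1$, $\chi_{n}=1$ on $[e\tau_{n+1},\tau_{n}/e]$, and
$|\chi_{n}^{(k)}(\tau)|\leq N(k)\tau^{-k}$. Then
$$
n^{9}\leq L_{n}:=\int\chi_{n}^{2}\,\frac{d\tau}{\tau}\leq Nn^{9}.
$$
Fix a smooth odd function $h$ with $|h|\leq1$ and $h=1$ on
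$[1,\infty)$. Define
$$
X_{1}=D_{z}+\sum_{n\geq n_{0}}\varrho_{n}\chi_{n}(\tau)\tau^{-1/2}
D_{[n]},
$$
$$
X_{2}=(\tanh z)^{r-1}D_{1},\qquad X_{3}=(\tanh z)^{r-1}D_{2},
$$
$$
a=1+\sum_{n\geq n_{0}}\frac{1}{n}\chi_{n}(\tau)\,
h\big(x^{[n+1]}/\varrho_{n+1}\big)\arctan(z/\sqrt{\tau}).
$$
The sums are understood to be zero for $\tau\leq0$. Our equation is
\begin{equation}\label{example}
\partial_{t}u=X_{1}(aX_{1}u)+X_{2}^{2}u+X_{3}^{2}u.
\end{equation}

The fields are divergence free. Taking a bracket with $X_{1}$
differentiates the coefficients of $X_{2}$ and $X_{3}$ in $z$. So
Assumption \ref{ass step} holds everywhere, and even uniformly. Since
$\log\varrho_{n}/\log\tau_{n+1}\to r/2$, the $k$th derivative in
$\tau$ of $X_{1}-D_{z}$ is $O(\tau^{(r-1)/2-k-\sigma})$ for every
$\sigma>0$. This proves (i).

For $\tau\leq\tau_{n}$ we have $|a-1|\leq2/n$. For $\tau\geq\tau_{n}$
the function $a$ is smooth with bounded derivatives. This proves (ii)
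if $n_{0}\geq2/\varepsilon$.

{\em Step 2. The diffusion.} Consider the diffusion in the time $\tau$
whose generator is the right side of \eqref{example}. On
$[\tau_{n+1},\tau_{n}]$ the function $a$ does not depend on $x^{[n]}$.
Hence $X_{1}a=D_{z}a$, and the equations are
$$
dz=D_{z}a\,d\tau+\sqrt{2a}\,dW^{0},\qquad
dM^{l}=\sqrt{2}\,(\tanh z)^{r-1}\,dW^{l},\quad l=1,2,
$$
$$
dx^{[n]}=\varrho_{n}\chi_{n}\tau^{-1/2}\,dz+dM^{[n]},\qquad
dx^{[n+1]}=dM^{[n+1]}.
$$
For $k>n_{0}$, start it at time $\tau_{k}$ from the point $y_{k}$
whose coordinate $x^{[k]}$ is $2\varrho_{k}$ and whose other
coordinates are zero. Below $N$ is independent of $k$, $n$, and
$n_{0}$. Since $|D_{z}a|\leq\tau^{-1/2}$ and $a\leq2$, we have
$\bE|z_{\tau}|^{q}\leq N(q)\tau^{q/2}$.

Let $n_{0}\leq n<k$. By the inequalities of Doob and Chebyshev, each
of the following fails with probability at most $Nn^{-2}$:
\begin{equation}\label{ev1}
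\sup_{\tau_{n+1}\leq\tau\leq\tau_{n}}|M^{l}_{\tau}-M^{l}_{\tau_{n+1}}|
\leq(n+1)\tau_{n}^{r/2}=\varrho_{n+1},\qquad l=1,2,
\end{equation}
\begin{equation}\label{ev2}
\Big|\int\chi_{n}\tau^{-1/2}\sqrt{2a}\,dW^{0}\Big|\leq nL_{n}^{1/2},
\qquad\int\chi_{n}^{2}\Big(1+\frac{z^{2}}{\tau}\Big)
\frac{d\tau}{\tau}\leq n^{2}L_{n}.
\end{equation}
Fix $n_{0}$ so large that, for every $k$, all of them hold
simultaneously with probability at least $7/8$.

On this event we claim that, for $n_{0}\leq n\leq k$,
\begin{equation}\label{memory}
x^{[n]}\geq2\varrho_{n}\quad\text{and}\quad x^{[n+1]}\geq0\quad
\text{at time }\tau_{n}.
\end{equation}
This is true for $n=k$. Suppose that it is true for $n+1$. By
\eqref{ev1}, $x^{[n+1]}\geq\varrho_{n+1}$ throughout
$[\tau_{n+1},\tau_{n}]$. Consequently, on this interval
$$
D_{z}a=n^{-1}\chi_{n}\tau^{-1/2}(1+z^{2}/\tau)^{-1}.
$$
By \eqref{ev2} and the Cauchy--Schwarz inequality,
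$$
\int\chi_{n}^{2}\Big(1+\frac{z^{2}}{\tau}\Big)^{-1}\frac{d\tau}{\tau}
\geq n^{-2}L_{n}.
$$
Since $x^{[n]}\geq0$ at time $\tau_{n+1}$ and $L_{n}\geq n^{9}$, at
time $\tau_{n}$ we get
$$
x^{[n]}\geq\varrho_{n}\big(n^{-3}L_{n}-nL_{n}^{1/2}\big)-\varrho_{n+1}
\geq2\varrho_{n}.
$$
This proves \eqref{memory}.

{\em Step 3. The solution.} We have
$\bE|x_{\tau_{n_{0}}}|\leq N+N\sum\varrho_{n}L_{n}<\infty$, uniformly
in $k$. Choose an even $\zeta\in C_{0}^{\infty}(\bR^{3})$ with
$0\leq\zeta\leq1$ such that $\zeta(x_{\tau_{n_{0}}})=1$ with
probability at least $7/8$ for every $k$. Put
$g(x)=\zeta(x)h(x^{[n_{0}]}/\varrho_{n_{0}})$. By \eqref{memory},
$$
\bE g(x_{\tau_{n_{0}}})\geq3/4-1/4=1/2.
$$

Add $\sigma\Delta u$ to the right side of \eqref{example}, and solve
the Cauchy problem on $(1/2-\tau_{n_{0}},1)$ with initial data $g$.
The solutions satisfy $|u^{\sigma}|\leq1$, and $u^{\sigma}$,
$Xu^{\sigma}$ are bounded in $L_{2}$. A weak limit $u$ as
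$\sigma\downarrow0$ is a bounded weak solution of \eqref{example}.

For $t<1/2$ the coefficients are smooth, with derivatives bounded
locally in $t$. So the probabilistic representation of $u^{\sigma}$
passes to the limit. Thus $u$ is continuous for $t<1/2$, and
$u(1/2-\tau,y)$ is the expectation of $g(x_{\tau_{n_{0}}})$ for the
diffusion started from $y$ at time $\tau$. The generator is invariant
under $x\mapsto-x$, and $g$ is odd. Therefore
$$
u(1/2-\tau_{k},y_{k})\geq1/2,\qquad u(1/2-\tau_{k},-y_{k})\leq-1/2.
$$
Since $\tau_{k}\to0$ and $y_{k}\to0$, we obtain (iii). \qed

\begin{remark}
These fields satisfy the hypotheses of \cite{Kr1}, so with $a=1$ the
equation is hypoelliptic in $x$. The discontinuity is not caused by a
change of rank either. Take $r=2$, add two variables $y^{1},y^{2}$,
and replace $X_{l+1}$ with $X_{l+1}+D_{y^{l}}$, $l=1,2$. Then $u$ is
still a solution, while $X_{1},X_{2},X_{3},[X_{1},X_{2}],[X_{1},X_{3}]$
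form a basis of $\bR^{5}$ at every point. These fields have all the
H\"older exponents in $t$ that a Wiener path has. Hence Theorem
\ref{thm spde} cannot be derived from those exponents alone. Its proof
uses the independence of the noise at different scales.
\end{remark}

\end{document}
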